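\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\qed}{\hfill $\square$\vskip .2cm}
\def\<{\langle}
\def\>{\rangle}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\sa{\mathsf a}
\def\sy{\mathsf s}
\def\eps{\varepsilon}
\def\Tr{{\rm Tr}\,}
\def\F{{\cal F}}
\def\N{{\cal N}}
\def\E{{\cal E}}
\def\tT{\widetilde T}
\def\tL{\widetilde L}
\def\wh{\widehat}

\begin{document}

\title{An invariance principle for the second-class particle in asymmetric
exclusion processes in dimensions $d\geq 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the path of a second-class particle in simple exclusion in
equilibrium, centered and normalized by its covariance, converges to Brownian
motion. This holds in every dimension $d\geq 2$, at every density, and for all
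finite-range irreducible rates. In $d=2$, when the rates have a drift, the
normalization is superdiffusive, the variance along the drift being
$t(\log t)^{2/3+o(1)}$. The limit also holds conditionally on the initial
configuration, in probability.
\end{abstract}

\noindent{\sl Abbreviated title}: Invariance principle for the second-class
particle\\[.15cm]
{\sl AMS subject classifications}: Primary 60K35; secondary 60F17.

\section{Introduction and Results}

The space-time covariance of simple exclusion in equilibrium is a multiple of
the transition function of a ``second-class'' particle. Many predictions about
fluctuations are most easily understood by treating this particle as a random
walk. When the rates have a drift, the walk should be diffusive in $d\geq 3$ and
have variance of order $t(\log t)^{2/3}$ in $d=2$ \cite{BKS}. This is, for
instance, the picture behind Sethuraman's lower bounds on the occupation-time
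variance in $d=2$ at density $1/2$ \cite{S}. The proofs in \cite{S}, however, go
through resolvents and say nothing about the path of the particle.

Much is now known about its position at a single time. In $d\geq 3$, the
fluctuation-dissipation equation of Landim and Yau \cite{LY} leads to Gaussian
density fluctuations and a central limit theorem for the second-class particle
\cite{CLO}, \cite{KLO}. In $d=2$, superdiffusivity was proved in \cite{LQSY},
and the exponent $2/3$ was found, for a Laplace transform, by Yau \cite{Yau}.
Recently Moulard \cite{M}, building on work on the stochastic Burgers equation
\cite{CMT}, obtained in $d=2$ the exact variance asymptotics, the limit of the
density field, and the central limit theorem for the second-class particle. He
assumes the asymmetry is ``uniaxial,'' that is, the antisymmetric part of the
rates is supported on a line. This excludes, for example, the process with jumps
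only up and to the right. He also raises the question of a limit at several
times, or of a functional limit, for the second-class particle, and remarks that
he knows of no such result even in $d\geq 3$. In $d=1$ the scale is $t^{2/3}$
\cite{BS}, and for totally asymmetric nearest-neighbor rates there is a
non-Brownian path limit \cite{RV}.

In this article, we prove the functional limit theorem in all $d\geq 2$, for
general rates and densities (Theorem \ref{main}). For rates in $d=2$ which have
a drift and are not uniaxial, the central limit theorem at a single time is also
not covered by the works above.
\vskip .2cm

{\it Model.} Let $p\geq 0$ be a finitely supported function on $\Z^d$, with
$p(0)=0$, whose support generates the group $\Z^d$. Simple exclusion is the
Markov process on $\{0,1\}^{\Z^d}$ with generator
$$LF(\eta)\ =\ \sum_{x,y}p(y-x)\eta_x(1-\eta_y)\big(F(\eta^{xy})-F(\eta)\big),$$
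where $\eta^{xy}$ is $\eta$ with the coordinates at $x$ and $y$ exchanged. Its
semigroup is denoted $T_s$. Fix $0<\rho<1$. The Bernoulli product measure
$P_\rho$ is invariant, and the adjoint $L^*$ in $L^2(P_\rho)$ corresponds to the
rates $p(-\cdot)$; see \cite{Liggett}. We write $\<\cdot,\cdot\>$ and $\|\cdot\|$
for the inner product and norm of $L^2(P_\rho)$, and also of $\ell^2$ spaces. Let
$$\chi=\rho(1-\rho),\qquad m=\sum_z zp(z),\qquad v=(1-2\rho)m.$$
\vskip .2cm

{\it Problem and Main Result.} Start two copies of the process, with the same
clocks, from configurations equal to $\eta$ off $x$, the first with $x$ empty and
the second with $x$ occupied. Call the first copy $\xi(s)$. The second is then
$\xi(s)+\delta_{R(s)}$, where $R(s)$ is the position of the second-class particle.
Let $\bar P^\eta_x$ be the law of the Markov process $(\xi,R)$, and $\F_s$ its
filtration. Let $\bar P=\int\bar P_0^\eta\,P_\rho(d\eta)$. It is standard that
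$\bar E[R(s)]=vs$. Define the diffusivity matrix
$$D(t)\ =\ t^{-1}\,{\rm Cov}_{\bar P}(R(t)).$$
Set $\iota=1$ if $d=2$, and $\iota=0$ if $d\geq 3$.

\begin{thm}\label{main}
Let $d\geq 2$. Under $\bar P$, as $t\to\infty$, the process
$$X_t(s)\ =\ (tD(t))^{-1/2}\big(R(st)-stv\big),\qquad 0\leq s\leq 1,$$
converges weakly in Skorokhod space to standard $d$-dimensional Brownian motion.
Moreover, for each bounded continuous functional $\Theta$,
$\bar E_0^\eta[\Theta(X_t)]$ converges in $P_\rho$-probability to the Brownian
expectation. For each $\eps>0$ there is a $C$ such that, for large $t$ and all
$k\in\R^d$,
\begin{equation}\label{Dbounds}
\begin{split}
C^{-1}\big(|k|^2+\iota(\log t)^{2/3-\eps}(m\cdot k)^2\big)\ &\leq\ k\cdot D(t)k\\
&\leq\ C\big(|k|^2+\iota(\log t)^{2/3+\eps}(m\cdot k)^2\big).
\end{split}
\end{equation}
\end{thm}

For uniaxial rates in $d=2$ with $m\neq0$, the normalization is made explicit by
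the formula for $D(t)$ in \cite{M}. Let $e_1=m/|m|$, let $e_2$ be an orthogonal
unit vector, and put
$$c_2=\sum_z p(z)(z\cdot e_2)^2,\qquad
c_1=(3/2\pi)^{2/3}|m|^{4/3}\chi^{2/3}c_2^{-1/3}.$$
Then the pair
$$\bigg(\frac{(R(st)-stv)\cdot e_1}{\sqrt{c_1t}\,(\log t)^{1/3}},\
\frac{R(st)\cdot e_2}{\sqrt{c_2t}}\bigg)$$
converges to planar Brownian motion. The theorems of \cite{M} and \cite{Yau} are
not otherwise used.
\vskip .2cm

{\it Gradient Bounds.} The difficulty is that the environment seen from $R(s)$
has no explicit invariant measure, so the particle might spend its time at
atypical places. We avoid this by controlling all starting points at once. Let
$\nabla_xF$ be the value of $F$ with $\eta_x=1$ minus its value with $\eta_x=0$.
By the definition of $R$,
\begin{equation}\label{grad}
\nabla_xT_sF(\eta)\ =\ \bar E^\eta_x\big[\nabla_{R(s)}F(\xi(s))\big].
\end{equation}
In particular, for $Y(\phi)=\sum_x\phi(x)(\eta_x-\rho)$, we have
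$\nabla_xT_sY(\phi)=\bar E_x^\eta[\phi(R(s))]$. The next bound turns $L^2$
estimates into uniform estimates on such expectations. From now on $t$ is large and
$$\ell\ =\ \log t.$$

\begin{prop}\label{smooth}
Fix $\beta>0$. Let $t\ell^{-\beta}\leq h\leq t$. Suppose $\sup|G|\leq t^\beta$, and
$G$ depends only on a set of sites of diameter at most $\sqrt t\,\ell^\beta$. Then
$$\Big\|\max_{|x|\leq t^2,\ \eta_x=0}|\nabla_xT_hG|\Big\|\ \leq\
C(\log\ell)^{1/2}h^{-d/4}\|G\|+Ct^{-\beta}.$$
\end{prop}

{\it Evolution of Linear Functions.} We will apply this bound to the error made
in replacing $T_hY(\phi)$ by a linear function. Write
$\wh\phi(k)=\sum_x\phi(x)e^{-ik\cdot x}$ for $k\in(-\pi,\pi]^d$, and let $dk$ have
total mass one.

\begin{prop}\label{linear}
The bounds (\ref{Dbounds}) hold. There are also positive matrices
$\bar D=\bar D_t$, satisfying $D(t)^{-1/2}\bar D D(t)^{-1/2}\to I$, with the
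following property. Let $P_h$ be the Fourier multiplier
$\exp\{h(ik\cdot v-k\cdot\bar Dk/2)\}$. Fix $\beta\geq 2$. If
$t\ell^{-\beta}\leq h\leq t$ and $\wh\phi$ is supported in
$|k|\leq\ell^\beta/\sqrt t$, then
\begin{equation}\label{lin}
\|T_hY(\phi)-Y(P_h\phi)\|^2\ \leq\ Ch\int\E(k)|\wh\phi(k)|^2dk,
\end{equation}
where $\E(k)=\iota\,\ell^{-1/13}(m\cdot k)^2+\ell^{-\beta}|k|^2$.
\end{prop}

The rate in (\ref{lin}) matters. In $d=2$, Proposition \ref{smooth} sees only
diffusive spreading, and so loses a power of $\ell$. Another power is lost in the
proof of tightness. The factor $\ell^{-1/13}$, which should be compared with
$m\cdot D(t)m\approx\ell^{2/3}$, is small enough to pay for both.

The proofs use duality as in \cite{LY}, \cite{S}, together with two further
tools. The first is a localization estimate, uniform in the degree, obtained by
placing Davies' exponential weights \cite{D} on the extreme point of a dual
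configuration. The second is a version of the iteration of \cite{LQSY},
\cite{Yau}, carried out along the semigroup with a modified energy, as in the
theory of hypocoercivity \cite{DMS}. The combination of localization and spectral
gap in Proposition \ref{smooth} is in the spirit of \cite{JLQY}.

\section{Some Preliminaries}

We collect the tools here, and prove Propositions \ref{smooth}, \ref{linear} and
Theorem \ref{main} in subsections 2.1--2.3. Constants, including those implied by
$\lesssim$, may depend on $d,p,\rho$ and on fixed parameters such as $\beta$,
$\eps$ or a degree. A quantity is {\it negligible} if it is smaller than every
power of $1/t$. Let $r_0$ be the Euclidean range of $p$.
\vskip .2cm

{\it Duality.} The functions $\Psi_B=\prod_{x\in B}(\eta_x-\rho)/\sqrt\chi$, for
finite $B\subset\Z^d$, are an orthonormal basis. We write $F=\sum_BF_B\Psi_B$, so
that $F_B=\chi^{|B|/2}E_\rho[\prod_{x\in B}\nabla_xF]$, and call $|B|$ the degree.
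A function of $B$ acts on $F$ by multiplying its coefficients. For example,
$1(B\subset\Lambda)$ is conditional expectation given the sites in $\Lambda$.

Let $\sy$ and $\sa$ be the even and odd parts of $p$, and let
$B_{x,y}=B\setminus\{x\}\cup\{y\}$. Then (cf. \cite{S})
$$L\ =\ S+(1-2\rho)A_0+2\sqrt\chi\,(A_+-A_-),$$
where $S^*=S$, $A_0^*=-A_0$, $A_+^*=A_-$, and
\begin{align*}
(SF)_B&=\sum_{x\in B,\,y\notin B}\sy(y-x)(F_{B_{x,y}}-F_B),\\
(A_0F)_B&=\sum_{x\in B,\,y\notin B}\sa(y-x)(F_{B_{x,y}}-F_B),\\
(A_-F)_B&=\sum_{x\in B,\,y\notin B}\sa(y-x)F_{B\cup\{y\}},\\
(A_+F)_B&=\sum_{\{x,y\}\subset B}\sa(y-x)(F_{B\setminus\{y\}}-F_{B\setminus\{x\}}).
\end{align*}
Note that $\sum_z z\sa(z)=m$ and $\sum_{x\in B,y\notin B}\sa(y-x)=0$. With
$\|F\|_1^2=\<F,-SF\>$, we have the energy inequality
\begin{equation}\label{energy}
\int_0^\infty\|T_sF\|_1^2\,ds\ \leq\ \tfrac12\|F\|^2.
\end{equation}
Writing an exchange as a product of exchanges allowed by $\sy$ gives the usual
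path bound
\begin{equation}\label{path}
\sum_x\|F(\eta^{x,x+z})-F(\eta)\|^2
=2\sum_B\sum_{x\in B,\,x+z\notin B}(F_{B_{x,x+z}}-F_B)^2\lesssim|z|^2\|F\|_1^2.
\end{equation}
\vskip .2cm

{\it Localization.} Let $e_1,\ldots,e_d$ be an orthonormal basis of $\R^d$ such
that $m$ is a multiple of $e_1$. Put $\gamma_1=\ell$ if $d=2$ and $m\neq0$. In all
other cases put $\gamma_i=1$. Define the norm
$$|x|_*\ =\ \max_i|x\cdot e_i|/\sqrt{\gamma_i}.$$
The word {\it ball} refers to this norm. Given $\tau$, define the widths
$$W_i(B)=\max_{x,y\in B}(x-y)\cdot e_i/\sqrt{\gamma_i\tau},\qquad W=\max_iW_i.$$

\begin{prop}\label{loc}
Let $\sqrt t\leq\tau\leq t$ and $0\leq s\leq\tau$.

(a) If $F$ depends only on the ball of radius $r'$ about $x$, then $T_sF$ is within
$Ce^{-r/\sqrt\tau}\|F\|$, in $L^2$, of its conditional expectation given the ball of
radius $r'+r$ about $x-vs$.

(b) For mean-zero $F$, $\|e^{W_i}T_sF\|\lesssim\|e^{W_i}F\|$.
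\end{prop}

{\it Proof.} Let $e=\pm e_i$ and $M(B)=M_e(B)=\max_{x\in B}x\cdot e$. Put
$g_\theta=1+\iota\big|\log|\theta|\big|$. We claim, for local mean-zero $f$ and
small $\theta\neq0$, that
\begin{equation}\label{form}
\<f,e^{\theta M}Le^{-\theta M}f\>\ \leq\
\big(-\theta\,v\cdot e+C\theta^2[1+(m\cdot e)^2g_\theta]\big)\|f\|^2.
\end{equation}

We begin with two inequalities which use only the motion of the highest point of
$B$. Fix $z_0\in\Z^d$ with $z_0\cdot e>2r_0$. Let $n(B)$ be the number of $x\in B$
with $x\cdot e\geq M(B)-2r_0$. For each integer $r\geq1$,
\begin{equation}\label{crowd}
X\ :=\ \sum_{B:\,n(B)\geq2}n(B)f_B^2\ \lesssim\ r^{-1}\|f\|^2+r\|f\|_1^2.
\end{equation}
Indeed, for such $B$ and $x$, let $B^0=B$ and $B^j=B_{x,x+jz_0}$. Then
$$f_B^2\ \leq\ \frac2r\sum_{j=1}^rf_{B^j}^2+2r\sum_{j=1}^r(f_{B^j}-f_{B^{j-1}})^2.$$
The point $x+jz_0$ is the unique highest point of $B^j$, and
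$|x\cdot e-M(B\setminus\{x\})|\leq2r_0$. So $B^j$ determines $(B,x,j)$ up to
boundedly many choices. Summing, and using (\ref{path}), gives (\ref{crowd}).

Call $B$ {\it simple} if only one of its points, denoted $x=x(B)$, satisfies
$x\cdot e\geq M(B)-r_0$. The second inequality is
\begin{equation}\label{pair}
\sum_{B\ {\rm simple}}f^2_{B\cup\{x+z_0\}}\ \lesssim\
g_\theta\big(\|f\|_1^2+\theta^2\|f\|^2\big).
\end{equation}
The half-space $\{y\cdot e>M(B)\}$ contains a lattice orthant with corner $x+z_0$.
For a function $u$ on an orthant, reflection and Fourier inversion give
$u({\rm corner})^2\lesssim g_\theta(\sum|\nabla u|^2+\theta^2\sum u^2)$. Apply this
to $u(y)=f_{B\cup\{y\}}$. The sets $B\cup\{y\}$ are distinct for distinct $(B,y)$,
so (\ref{pair}) follows from (\ref{path}).

Now let $S(B,B')$ and $A(B,B')$ be the matrix entries of $S$ and $A=L-S$, and write
$\delta=M(B')-M(B)$. The left side of (\ref{form}) equals
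$$-\|f\|_1^2+2\sum_{\delta>0}\big[S(B,B')(\cosh\theta\delta-1)
-A(B,B')\sinh\theta\delta\big]f_Bf_{B'}.$$
In a nonzero term, $B'$ is $B_{x,x+z}$ or $B\cup\{x+z\}$, with $x\in B$ and
$|z|\leq r_0$, and $x+z$ is the unique highest point of $B'$. The entries are
bounded. Each $B'$ occurs boundedly often, and each $B$ at most $Cn(B)$ times. If
$B$ is not simple, then $n(B),n(B')\geq2$, so these terms contribute
$O(|\theta|X)$. The terms with $B$ simple contribute $O(\theta^2\|f\|^2)$ plus
$$-2\theta\sum_{B\ {\rm simple}}f_B\sum_z\sa(z)(z\cdot e)_+
\big[(1-2\rho)f_{B_{x,x+z}}-2\sqrt\chi\,f_{B\cup\{x+z\}}\big].$$
By (\ref{path}), replacing $f_{B_{x,x+z}}$ by $f_B$ and $f_{B\cup\{x+z\}}$ by
$f_{B\cup\{x+z_0\}}$ costs $O(|\theta|\|f\|\|f\|_1)$. Since
$2\sum_z\sa(z)(z\cdot e)_+=m\cdot e$, what remains is, by (\ref{pair}), at most
$$-\theta\,v\cdot e\,\|f\|^2+C|\theta|X
+C|\theta||m\cdot e|\,\|f\|\,g_\theta^{1/2}\big(\|f\|_1^2+\theta^2\|f\|^2\big)^{1/2}.$$
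Use (\ref{crowd}) with $r$ a small multiple of $1/|\theta|$. All terms containing
$\|f\|_1$ are then absorbed by $-\|f\|_1^2$, and (\ref{form}) is proved.

For local $F$, the function $T_sF$ is approximated by local functions with errors
decaying faster than exponentially in the radius of the support. So (\ref{form})
applies to $f=e^{\theta M}T_sF$. Hence, for $|\theta|$ of order
$(\gamma_i\tau)^{-1/2}$, $s\leq\tau$ and mean-zero $F$,
\begin{equation}\label{davies}
\|e^{\theta(M+s\,v\cdot e)}T_sF\|\ \lesssim\ \|e^{\theta M}F\|.
\end{equation}
Part (a) follows on taking $\theta=(\gamma_i\tau)^{-1/2}$ in each of the $2d$
directions.

For (b), classify sets $B$ by the integer parts $(j,j')$ of $M_{e_i}$ and
$M_{-e_i}$, in units of $\sqrt{\gamma_i\tau}$. At time $s$ use instead the integer
parts of $M_{\pm e_i}\pm s\,v\cdot e_i$. By (\ref{davies}) with
$\theta=\pm4(\gamma_i\tau)^{-1/2}$, the block of $T_s$ between two classes at
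$\ell^\infty$-distance $n$ has norm $\lesssim e^{-4n}$. As $W_i=j+j'+O(1)$, the
weight changes by a factor $\lesssim e^{2n}$. Schur's test finishes the proof. \qed

Applying (a) to $F=\eta_x$ gives, for $B\neq\emptyset$ and $s\leq\tau$,
\begin{equation}\label{coeff}
|(T_s\eta_x)_B|\ \lesssim\ \exp\Big\{-\max_{y\in B}|y-x+vs|_*/\sqrt\tau\Big\}.
\end{equation}
Since $\bar P(R(s)=x)=E_\rho[\nabla_0T_s\eta_x]$, we obtain for each fixed $j$
\begin{equation}\label{tail}
\bar P(R(s)=x)\lesssim e^{-|x-vs|_*/\sqrt\tau},\qquad
\bar E|R(s)-vs|^j\lesssim(\ell^2\sqrt\tau)^j.
\end{equation}
\vskip .2cm

{\it ``Free Particle'' Kernels and Enhanced Dissipation.} In this paragraph $d=2$.
For $g\in L^2(P_\rho)$, let $f_n(x_1,\ldots,x_n)=g_{\{x_1,\ldots,x_n\}}$ on tuples of
distinct points. Following \cite{LQSY}, \cite{B}, we extend $f_n$ to all of
$(\Z^2)^n$. To a tuple with repetitions we give the value at a tuple of distinct
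points within bounded distance, chosen by a rule which respects translations and
keeps $f_n$ symmetric. Let $\nabla f_n$ denote the lattice gradient in all
variables. Then $\|f_n\|\lesssim\|g\|$ and, by (\ref{path}),
$\|\nabla f_n\|\lesssim\|g\|_1$.

Let $\Tr f_n$ be the restriction of $f_n$ to $x_1=x_2$. Let $\|\cdot\|_c$ be the
$\ell^2$ norm over ``collisions,'' that is, tuples with two points within distance
$r_0$. Put $\N^2=\|g\|_1^2+\|g\|^2/t$. We have
\begin{equation}\label{trft}
\wh{\Tr f_n}(k,k_3,\ldots)\ =\ \int\wh f_n(k-q,q,k_3,\ldots)\,dq
\end{equation}
and $\int(t^{-1}+|q|^2)^{-1}dq\lesssim\ell$. So, by the Schwarz inequality,
\begin{equation}\label{trace}
\|f_n\|_c\ \lesssim\ \|\Tr f_n\|+\|\nabla f_n\|\ \lesssim\ \sqrt\ell\,\N.
\end{equation}
Along the semigroup this can be improved. Write ${\bf k}=(k_1,\ldots,k_n)$.

\begin{prop}\label{enh}
Let $d=2$, $m\neq0$, and let $f_n=f_n(s)$ be the kernels of $T_sg$. For each
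$n\geq1$ and $\eps>0$,
\begin{align}
\ell^{2/3-\eps}\int_0^t\int_{|{\bf k}|\leq t^{-1/4}}(m\cdot k_1)^2|\wh f_n|^2
\,d{\bf k}\,ds\ &\lesssim\ \|g\|^2,\label{enh1}\\
\int_0^t\|\Tr f_{n+1}\|^2ds\ &\lesssim\ \ell^{2/3+\eps}\|g\|^2.\label{enh2}
\end{align}
\end{prop}

{\it Proof.} We may take $g$ real, in the domain of $L$, with $\|g\|=1$. Write
$g_s=T_sg$, and let $\N$ refer to $g_s$. By (\ref{energy}), $\int_0^t\N^2ds\leq2$.
Call $\Gamma=\Gamma(t)\in[1,\ell]$ {\it admissible} if
$\int_0^t\|\Tr f_n\|^2ds\lesssim\Gamma$ for every $n\geq2$. By (\ref{trace}),
$\Gamma=\ell$ is admissible. Let $K_0=\exp(-\ell^{1/10})$.

{\it Step 1.} We show that, if $\Gamma$ is admissible and $1/t\leq K\leq K_0$, then
\begin{equation}\label{step}
b\int_0^t\int_{|{\bf k}|\leq K}(m\cdot k_1)^2|\wh f_n|^2d{\bf k}\,ds\ \lesssim\ 1,
\qquad b:=\Gamma^{-1/2}\log(1/K).
\end{equation}
Note that $\ell^{-1}\leq b\leq\ell$, while positive powers of $K$ are smaller than
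every power of $1/\ell$.

Let $\partial_j$ be the multiplier $i\,m\cdot k_j$. Define real functions $F$ on
$(\Z^2)^n$ and $u$ on $\Z^2$ by
$$\wh F=1(|{\bf k}|\leq K)\,\wh{\partial_1f_n},\qquad
\wh u(q)=\frac{1(K^{1/10}\leq|q|\leq K^{1/20})}{|q|^2+\Gamma(m\cdot q)^2}.$$
In polar coordinates one sees that $u(0)$ is of exact order $b$, and
$$\|\nabla u\|^2+\Gamma\|\partial u\|^2\lesssim b,\qquad
\|u\|\lesssim K^{-1/10},\qquad\int|q|^{-2}\wh u^2dq\lesssim K^{-2/5}.$$
Also $|u(z)-u(0)|\lesssim K^{1/10}$ for $|z|\leq r_0$. Put
$$\Phi(x_1,\ldots,x_{n+1})=u(x_{n+1}-x_1)F(x_1,\ldots,x_n),\qquad
I\Phi=\sum_{\rm distinct}\Phi(x)\Psi_{\{x_1,\ldots,x_{n+1}\}}.$$
Then $\|\nabla\Phi\|\lesssim\sqrt b\|F\|$ and
$\|\partial_j\Phi\|\lesssim\sqrt{b/\Gamma}\|F\|$ for each $j$. A function $\psi$ on
$\Z^2$ with frequencies at most $\kappa$ satisfies
$\sup|\psi|\lesssim\kappa\|\psi\|$. Using this in one variable, we get
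$\|\nabla\Phi\|_c\lesssim K^{1/20}\|\nabla\Phi\|$. In the same way, the norm of
$\Phi$ over collisions which involve one of $x_2,\ldots,x_n$ is
$\lesssim K\|u\|\|F\|$. Finally, if $\Phi'$ is built in the same way from any $F'$
in place of $F$, Fourier transformation in $x_{n+1}$ gives
\begin{equation}\label{zeromass}
|\<f_{n+1},\Phi'\>|\ \lesssim\ K^{-1/5}\N\|F'\|.
\end{equation}

We compute the four parts of $\<Lg_s,I\Phi\>$. Let $\nabla_{j,z}$ be the increment
when $x_j$ is moved by $z$. Let $\sum'$ be the sum over those $x$ for which
$x_1,\ldots,x_{n+1},x_j+z$ are distinct. The multiplier of
$\sum_z\sa(z)\nabla_{j,z}$ is $i\,m\cdot k_j+O(|k_j|^3)$.

First, $|\<Sg_s,I\Phi\>|\lesssim\N\|\nabla\Phi\|\lesssim\sqrt b\,\N\|F\|$.

Second,
$$\<A_0g_s,I\Phi\>\ =\ -\sum_{j,z}\sa(z){\sum}'f_{n+1}(x)\nabla_{j,z}\Phi(x).$$
Dropping the prime costs
$C\|f_{n+1}\|_c\|\nabla\Phi\|_c\lesssim\N\|\nabla\Phi\|$. Replacing
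$\sum_z\sa(z)\nabla_{j,z}$ by $\partial_j$ costs no more. The function
$\sum_j\partial_j\Phi$ is built from $F'=\sum_j\partial_jF$, and
$\|F'\|\lesssim K\|F\|$. By (\ref{zeromass}), this part is also
$O(\sqrt b\,\N\|F\|)$.

Third, by the symmetry $(x_j,z)\mapsto(x_j+z,-z)$,
$$\<A_-g_s,I\Phi\>\ =\ -\frac12\sum_{j,z}\sa(z){\sum}'f_{n+2}(x,x_j+z)
\nabla_{j,z}\Phi(x).$$
Replace $f_{n+2}(x,x_j+z)$ by $f_{n+2}(x,x_j)$, drop the prime, and replace
$\sum_z\sa(z)\nabla_{j,z}$ by $\partial_j$. By (\ref{trace}), and since $\Phi$ has
frequencies $O(K^{1/20})$, each change costs $O(\N\|\nabla\Phi\|)$. Thus
$$|\<A_-g_s,I\Phi\>|\ \lesssim\
\sqrt b\,\big(\N+\Gamma^{-1/2}\|\Tr f_{n+2}\|\big)\|F\|.$$

Fourth, with $x^{(j)}$ denoting $x$ with $x_j$ deleted,
$$\<A_+g_s,I\Phi\>\ =\ \sum_{\rm distinct}\Phi(x)\sum_{j<j'}\sa(x_{j'}-x_j)
\big[f_n(x^{(j')})-f_n(x^{(j)})\big].$$
The bracket is an increment of $f_n$ over a bounded distance. So collisions
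involving $x_2,\ldots,x_n$ contribute $O(K^{9/10}\N\|F\|)$. Up to this error, the
sum is
$$-\sum_z\sa(z)u(z)\<F,\nabla_{1,z}f_n\>\ =\ -u(0)\|F\|^2+O(K^{1/10}\N\|F\|).$$

The time derivative of $\Phi$ is built from a function $F'$ whose norm is at most
$CK$ times that of the degree $n$ part of $Lg_s$. By the duality formulas and
(\ref{trace}), $\|F'\|\lesssim K\sqrt\ell\,\N$. We use (\ref{zeromass}), and
(\ref{trace}) for the tuples with repetitions, to get
$|\<g_s,I(d\Phi/ds)\>|\lesssim\N^2$. Altogether, for some $c>0$,
$$\frac d{ds}\<g_s,I\Phi\>\ \leq\
-cb\|F\|^2+C\N^2+C\Gamma^{-1}\|\Tr f_{n+2}\|^2.$$
As $|\<g_s,I\Phi\>|\lesssim K\|u\|\lesssim1$, integration gives (\ref{step}).

{\it Step 2.} We show that, if $\Gamma$ is admissible, so is
$\ell^{1/2}\Gamma^{1/4}$. Split the integral in (\ref{trft}) according to the size
of ${\bf k}=(k-q,q,k_3,\ldots)$, and apply the Schwarz inequality to each piece. The
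pieces $|{\bf k}|>K_0$ and $|{\bf k}|\leq t^{-1/2}$ have squared norms
$\lesssim\ell^{1/10}\N^2$ and $\lesssim\N^2$.

The rest is covered by the ranges $K^2<|{\bf k}|\leq K$, where
$K=K_0^{2^j}\geq t^{-1/2}$. On such a range use the weight
$|{\bf k}|^2+b(m\cdot q)^2$. This is allowed by (\ref{step}) and the symmetry of
$f_n$. Each dyadic shell $|{\bf k}|\approx r$ contributes at most
$$C\int_{|q|\leq r}\frac{dq}{r^2+b(m\cdot q)^2}\ \lesssim\ b^{-1/2},$$
and there are $O(\log(1/K))$ shells. So the squared norm of this piece, integrated
in time, is $\lesssim\Gamma^{1/4}(\log(1/K))^{1/2}$. These bounds increase
geometrically in $j$, and the triangle inequality gives the assertion.

The map $x\mapsto1/2+x/4$ is a contraction with fixed point $2/3$. So
$\ell^{2/3+\eps}$ is admissible after finitely many repetitions, which is
(\ref{enh2}). Then (\ref{step}) with $K=t^{-1/4}$ gives (\ref{enh1}). \qed

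\subsection{Proof of Proposition \ref{smooth}}

Let $[F](\eta)=\sup_{x:\eta_x=0}|\nabla_xF(\eta)|$. Since $\xi$ is itself an
exclusion process and $R(s)$ is one of its holes, (\ref{grad}) gives
$[T_sF]\leq T_s[F]$. Hence
\begin{equation}\label{mono}
\|[T_sF]\|\ \leq\ \|[F]\|.
\end{equation}

Partition $\Z^d$ into cubes $Q$ of side $w\geq t^{1/3}$. Let $\Pi_w$ be conditional
expectation given the numbers of particles in all cubes. The spectral gap of
symmetric exclusion in a cube is at least $c/w^2$, uniformly in the number of
particles \cite{LuY}. By tensorization,
\begin{equation}\label{gap}
\|F-\Pi_wF\|\ \lesssim\ w\|F\|_1.
\end{equation}
Suppose $F$ depends on a set of diameter at most $w\ell^C\leq t$. We claim
\begin{equation}\label{sob}
\|[\Pi_wF]\|^2\ \lesssim\ (\log\ell)\,w^{2-d}\|F\|_1^2+e^{-\sqrt t}\sup F^2.
\end{equation}
Let $n_Q$ be the number of holes in $Q$. Outside an event of probability
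$O(e^{-\sqrt t})$, we have $n_Q\geq(1-\rho)w^d/2$ for all cubes which meet the
support of $F$, and for their neighbors. Let $a_Q$ be the common value of
$\nabla_x\Pi_wF$ at holes $x\in Q$, with $a_Q=0$ if $Q$ misses the support. The
Green function of a box of side $\ell^C$ in $\Z^d$ is $O(\log\ell)$, so
$$\max_Qa_Q^2\ \lesssim\ (\log\ell)\sum_{Q\sim Q'}(a_Q-a_{Q'})^2.$$
Filling a uniformly chosen hole of a uniform configuration gives a uniform
configuration with one more particle. Therefore, by Jensen's inequality,
$(a_Q-a_{Q'})^2$ is at most the conditional expectation of
$$\frac1{n_Qn_{Q'}}\sum_{x\in Q,\,y\in Q'}(1-\eta_x)(1-\eta_y)
\big(F(\eta+\delta_x)-F(\eta+\delta_y)\big)^2.$$
By (\ref{path}), the sum over $Q\sim Q'$ has expectation
$\lesssim w^{-2d}w^{d+2}\|F\|_1^2$ on the good event. This proves (\ref{sob}).

We now iterate. Let $h_j=h/(2j^2)$ and $w_j=\lfloor c\sqrt{h_j}\rfloor$ for
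$1\leq j\leq J=\lceil\ell^2\rceil$, with $c$ small. Put $G_0=G$. Given $G_{j-1}$,
use (\ref{energy}) to choose $s_j\leq h_j$ such that
$\|T_{s_j}G_{j-1}\|_1^2\leq\|G_{j-1}\|^2/(2h_j)$. Let $F_j$ be the conditional
expectation of $T_{s_j}G_{j-1}$ provided by Proposition \ref{loc}(a), with $\tau=t$
and $r=\ell^2\sqrt t$. The error $T_{s_j}G_{j-1}-F_j$ has norm
$\lesssim e^{-\ell^2}\|G_{j-1}\|$. Only polynomially many bonds meet the support of
$F_j$, so $\|F_j\|_1^2\leq2\|G_{j-1}\|^2/h_j$. Set
$$G_j\ =\ F_j-\Pi_{w_j}F_j.$$
By (\ref{gap}), $\|G_j\|\leq\|G_{j-1}\|/2$ when $c$ is small. Also
$\sup|G_j|\leq2^jt^\beta$, and all supports have diameter at most $\sqrt t\,\ell^C$.

Since $\sum h_j<h$, we have
$$T_hG\ =\ \sum_{j=1}^JT_{h-s_1-\cdots-s_j}\Pi_{w_j}F_j+G',$$
where $\|G'\|\lesssim(2^{-J}+Je^{-\ell^2})\|G\|$ is negligible. So is
$\|\max_{|x|\leq t^2}|\nabla_xG'|\|\lesssim t^d\|G'\|$. By (\ref{mono}) and
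(\ref{sob}), the $j$th term contributes at most
$C(\log\ell)^{1/2}h_j^{-d/4}2^{-j}\|G\|$, plus a negligible amount. Summing over $j$
completes the proof. \qed

\subsection{Proof of Proposition \ref{linear}}

{\it Step 1: The moving frame.} Define translation by $y\in\R^d$ on $L^2(P_\rho)$
as multiplication by $e^{-ik\cdot y}$, where $k\in(-\pi,\pi]^d$ is the spectral
variable of the lattice translations (the total momentum). It is unitary, and
commutes with every operator which commutes with lattice translations. Let $\tT_s$
be $T_s$ composed with translation by $vs$, and let $\tL$ be the generator of this
semigroup. Then (\ref{energy}), Proposition \ref{loc}(b) and Proposition \ref{enh}
hold for $\tT_s$ and its adjoint. By (\ref{grad}),
$$\tT_sY(\phi)=Y(\pi_s\phi)+N_s\phi,$$
where $\pi_s$ is the multiplier $\pi_s(k)=\bar E[e^{ik\cdot(R(s)-vs)}]$, and
$N_s\phi$ is the part of degree at least $2$. By translation invariance, there is a
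function $\nu_s\geq0$ such that
$$\|N_s\phi\|^2\ =\ s\int\nu_s(k)|\wh\phi(k)|^2dk.$$
Inequalities between such translation-invariant forms are equivalent to
inequalities for almost every $k$. Below, $k$ and the support of $\wh\phi$ are
always restricted to $|k|\leq\ell^\beta/\sqrt t$.

For $s\leq\tau$ and $\sqrt t\leq\tau\leq t$, contractivity and (\ref{tail}) give
\begin{equation}\label{crude}
\|(\tT_s-1)Y(\phi)\|^2\leq2\chi\int(1-{\rm Re}\,\pi_s)|\wh\phi|^2dk
\lesssim\ell^4\tau\|\nabla\phi\|^2.
\end{equation}
In particular $\nu_\tau(k)\lesssim\ell^4|k|^2$. We will improve this bound by
iteration.

We also need a weighted version of (\ref{crude}). Let $n=\lceil\ell^4\rceil$ and
$t^{3/4}\leq\tau\leq t$, and put $Z=(\tT_{\tau/n}-1)Y(\phi)$. The function
$\tL Y(\phi)$ has norm $\lesssim\|\nabla\phi\|$, and its coefficients are supported
on sets of bounded diameter. Proposition \ref{loc}(b), at scale $\tau/n$, gives
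$\|e^{\sqrt nW_i}Z\|\lesssim\tau\|\nabla\phi\|$. Using this where $W_i>1$, and
(\ref{crude}) elsewhere, we get $\|e^{W_i}Z\|\lesssim\ell^2\sqrt\tau\|\nabla\phi\|$.
As $(\tT_\tau-1)Y(\phi)=\sum_{j<n}\tT_{j\tau/n}Z$, another use of Proposition
\ref{loc}(b) yields $\|e^WN_\tau\phi\|\lesssim\ell^6\sqrt\tau\|\nabla\phi\|$.
Splitting at $W=C\log\ell$, with $C$ large, we conclude
\begin{equation}\label{weighted}
\|(1+W)^3N_\tau\phi\|^2\ \leq\
\ell^{o(1)}\tau\int\big(\nu_\tau(k)+\ell^{-\beta}|k|^2\big)|\wh\phi|^2dk.
\end{equation}
\vskip .2cm

{\it Step 2: Averaging over scales.} Let $J=\lceil\ell^{1/4}\rceil$, and let
$t2^{-CJ}\leq H\leq t$ for some fixed $C$. Put $\tau_j=H2^{-J-j}$ for
$1\leq j\leq J$, and define
$${\cal A}=\frac1J\sum_j\frac1{\tau_j}\int_0^{\tau_j}\tT_s\,ds,\qquad
V=\frac1J\sum_j\frac{N_{\tau_j}}{\tau_j},\qquad
\bar D_H=\frac1J\sum_jD(\tau_j).$$
Let $\omega(k)=k\cdot\bar D_Hk/2$ and $\wh\phi_s=e^{-s\omega}\wh\phi$. We have
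$\tL{\cal A}=J^{-1}\sum_j(\tT_{\tau_j}-1)/\tau_j$. By (\ref{tail}),
$$\frac1J\sum_j\frac{\pi_{\tau_j}(k)-1}{\tau_j}
=-\omega(k)+O(\ell^6\sqrt{\tau_1}|k|^3).$$
By (\ref{crude}), $\|({\cal A}-1)Y(\phi)\|\lesssim\ell^2\sqrt{\tau_1}\|\nabla\phi\|$.
Let $H\ell^{-\beta}\leq h\leq H$, and integrate the $s$-derivative of
$\tT_{h-s}{\cal A}Y(\phi_s)$ over $[0,h]$. Since $h|k|^2\leq\ell^{2\beta}$, we obtain
\begin{equation}\label{duhamel}
\tT_hY(\phi)-Y(\phi_h)\ =\ \int_0^h\tT_{h-s}V\phi_s\,ds
+O\big(\ell^C2^{-J/2}\sqrt h\,\|\nabla\phi\|\big)
\end{equation}
in $L^2$. Define
$$\bar\nu(k)=\max_j\nu_{\tau_j}(k)+\ell^{-\beta}|k|^2,\qquad
\|\phi\|_{\bar\nu}^2=\int\bar\nu|\wh\phi|^2dk.$$
In Steps 3 and 4 we prove, for large $t$,
\begin{equation}\label{contract}
\|\tT_hY(\phi)-Y(\phi_h)\|^2\ \leq\
h\,\ell^{-1/13}\int\big(\bar\nu(k)+\iota(m\cdot k)^2\big)|\wh\phi|^2dk.
\end{equation}
The error term in (\ref{duhamel}) is much smaller than this. So it is enough to
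bound $\int_0^h\<\tT^*_{h-s}g,V\phi_s\>ds$ for $\|g\|=1$.
\vskip .2cm

{\it Step 3: High degrees.} Let $n_0=3$ if $d=2$, and $n_0=2$ if $d\geq3$. Let $V_j$
be the part of $N_{\tau_j}\phi/\tau_j$ of degree at least $n_0$. We show that the
$V_j$ are almost orthogonal in the norm $\|F\|_{-1}=\|(-S)^{-1/2}F\|$.

Suppose $F$ is supported on sets with $|B|\geq n_0$ and $W(B)\leq r$, where
$r\geq1$ and $W$ is at scale $\tau$. The matrix $e^{uS}$ is the symmetric
transition kernel of symmetric exclusion $B(u)$ on finite sets. By Schur's test,
$$\<F,e^{uS}F\>\ \leq\ \|F\|^2\sup_{|B|\geq n_0}P_B\big(W(B(u))\leq r\big).$$
By the stirring construction we may discard all but $n_0$ points of $B$. Cover
$\R^d$ by balls $U$ of radius $2r\sqrt\tau$, with bounded overlap, so that every set
with $W\leq r$ lies in one of them. Let $Z$ be the random walk with rates $\sy$.
Liggett's inequality (\cite{Liggett}, Proposition VIII.1.7) gives
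$P_B(B(u)\subset U)\leq\prod_{x\in B}P_x(Z(u)\in U)$. Summing over $U$, the supremum
above is $\lesssim\sup_{x,U}P_x(Z(u)\in U)^{n_0-1}$.

Put $z=\tau/u$. In $d=2$, the standard concentration bounds for $Z\cdot e_2$ and for
$Z$ give $P_x(Z(u)\in U)\lesssim\min(r\sqrt z,\,r^2\sqrt\ell\,z)$. In $d\geq3$, this
probability is $\lesssim(r^2z)^{3/2}$. Take $u=1/\mu$. In all cases,
$$\|1(-S\leq\mu)F\|^2\lesssim r^4\mu\tau\,\vartheta(\mu\tau)^2\|F\|^2,\qquad
\vartheta(z)^2:=\min(\ell\sqrt z,\,1,\,1/z).$$
Decompose $V_j$ according to the integer part of $W$, and use (\ref{weighted}). This
gives
$$\mu^{-1/2}\|1(-S\leq\mu)V_j\|\ \leq\
\ell^{o(1)}\vartheta(\mu\tau_j)\|\phi\|_{\bar\nu}.$$
The sum of $\vartheta$ along any dyadic sequence is $O(\log\ell)$. Summing over
dyadic $\mu$, with Young's convolution inequality, we get
$$\Big\|\frac1J\sum_jV_j\Big\|_{-1}^2\ \leq\
\frac{\ell^{o(1)}}{J^2}\sum_\mu\Big(\sum_j\vartheta(\mu\tau_j)\Big)^2
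\|\phi\|^2_{\bar\nu}\ \leq\ \ell^{-1/4+o(1)}\|\phi\|_{\bar\nu}^2.$$
With (\ref{energy}) and $|\wh\phi_s|\leq|\wh\phi|$, this bounds the contribution of
degrees at least $n_0$ as required. In particular (\ref{contract}) holds in
$d\geq3$.
\vskip .2cm

{\it Step 4: Degree two in $d=2$.} Let
$$c_{\tau,k}(y)\ =\ E_\rho\Big[\nabla_y\bar E_0^\eta
\big[e^{ik\cdot(R(\tau)-v\tau)}\big]\Big],$$
which vanishes at $y=0$. By (\ref{grad}),
$$(N_\tau\phi)_{\{x,y\}}=\chi\int\wh\phi(k)e^{ik\cdot x}c_{\tau,k}(y-x)\,dk.$$
So the degree two kernel of $N_{\tau_j}\phi/\tau_j$, extended by zero to the
diagonal, has Fourier transform $\chi\wh\phi(k)a_j(q)$ at $(k-q,q)$. Here
$a_j=\wh c_{\tau_j,k}/\tau_j$. We have
\begin{align}
\int|a_j|^2dq&\lesssim\bar\nu(k)/\tau_j,\qquad
\sup|a_j|^2\leq\ell^{o(1)}\sqrt{\gamma_1}\,\bar\nu(k),\label{a1}\\
a_j(q)&=-2i\,m\cdot k+O\big(\ell^C\sqrt{\tau_j}\,|k|(|q|+|k|)\big).\label{a2}
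\end{align}
The first bound is the definition of $\nu$. The second follows from
(\ref{weighted}) and the Schwarz inequality, since
$\sum_y(1+|y|_*/\sqrt\tau)^{-6}\lesssim\sqrt{\gamma_1}\,\tau$.

To see (\ref{a2}), let $|\psi(z)|\leq|z|^n$ with $n=1$ or $2$, and put
$c^\psi(y)=E_\rho[\nabla_y\bar E_0^\eta\psi(R(\tau)-v\tau)]$. Bessel's inequality
and (\ref{tail}) give $\|c^\psi\|\lesssim(\ell^2\sqrt\tau)^n$. For $y\neq0$ we also
have $c^\psi(y)=\chi^{-1}\sum_x\psi(x-v\tau)(T_\tau\eta_x)_{\{0,y\}}$. By
(\ref{coeff}), this is $O(t^C\exp\{-|y|_*/(4\sqrt\tau)\})$. Therefore
$$\sum_y\big(1+|y|/\sqrt\tau\big)|c^\psi(y)|\ \lesssim\ \ell^C\tau^{(n+1)/2}.$$
Expand $e^{ik\cdot z}$ to first order, and $e^{-iq\cdot y}$ to order zero. The
remainders give the error in (\ref{a2}). By Russo's formula, the main term of
$\wh c_{\tau,k}(q)$ is
$$ik\cdot\sum_yE_\rho\big[\nabla_y\bar E_0^\eta R(\tau)\big]
=ik\cdot\frac d{d\rho}\bar E[R(\tau)]=-2i\tau\,m\cdot k.$$

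Now split $a_j$ into three parts, according to whether $|q|^2\tau_j$ is less than
$\ell^{-\beta'}$, between $\ell^{-\beta'}$ and $\ell^{\beta'}$, or greater than
$\ell^{\beta'}$. Here $\beta'$ is a large constant. On the third part,
$\int|q|^{-2}|a_j|^2dq\lesssim\ell^{-\beta'}\bar\nu$ by (\ref{a1}), and
(\ref{energy}) suffices.

Let $a$ be the average over $j$ of the first two parts. For given $q$, only
$O(\log\ell)$ of the middle parts are nonzero. Using (\ref{a2}) for the first parts,
and (\ref{a1}) for the middle ones,
$$|a(q)|^2\ \lesssim\ (m\cdot k)^2+\ell^{o(1)}J^{-2}\sqrt{\gamma_1}\,\bar\nu(k).$$
Also, $a$ is supported in $|q|^2\leq\ell^{\beta'}/\tau_J$. Suppose $m\neq0$. On this
support $|(k-q,q)|\leq t^{-1/4}$. So, by (\ref{energy}) and (\ref{enh1}), we may pair
with the degree two kernel of $\tT^*_{h-s}g$ using the weight
$t^{-1}+|q|^2+\ell^{2/3-\eps}(m\cdot q)^2$. Since $\log(t/\tau_J)\lesssim J$,
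$$\int_{|q|^2\leq\ell^{\beta'}/\tau_J}
\frac{dq}{t^{-1}+|q|^2+\ell^{2/3-\eps}(m\cdot q)^2}\ \lesssim\
J\ell^{-1/3+\eps}\ \lesssim\ \ell^{-1/12+\eps}.$$
As $J^{-2}\sqrt{\gamma_1}\leq1$, this proves (\ref{contract}) when $\eps$ is small.
If $m=0$, the last integral is $O(J)$ and $\gamma_1=1$, so (\ref{contract}) follows
again.
\vskip .2cm

{\it Step 5: Iteration.} Taking $h=H$ in (\ref{contract}) gives
$$\nu_H(k)\ \leq\ \ell^{-1/13}\max_j\nu_{\tau_j}(k)+\E(k).$$
Each $\tau_j$ is at least $H2^{-2J}$. We iterate $\lceil13(\beta+4)\rceil$ times, and
then use $\nu_\tau\lesssim\ell^4|k|^2$. The result is
\begin{equation}\label{nu}
\nu_s(k)\ \lesssim\ \E(k)\qquad\hbox{for }t2^{-2J}\leq s\leq t.
\end{equation}
Now (\ref{contract}) with $H=t$ gives (\ref{lin}), with $\bar D=\bar D_t$.
\vskip .2cm

{\it Step 6: The diffusivity.} Keep $H=t$, and let
$Q(k)=|k|^2+\iota\ell^{2/3-\eps}(m\cdot k)^2$. By (\ref{lin}),
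\begin{equation}\label{char}
\pi_s(k)=e^{-s\omega(k)}+o(1)\qquad\hbox{for }t/2\leq s\leq t,\ \
|k|\lesssim t^{-1/2}.
\end{equation}
Apply (\ref{energy}), and (\ref{enh1}) with $n=1$, to $g=Y(\phi)$. This gives
$Q(k)\int_0^t|\pi_s(k)|^2ds\leq C$. Choose $k$ so that $tQ(k)$ is a large constant.
Then (\ref{char}) forces $t\omega(k)\geq1$. By homogeneity, $\omega\gtrsim Q$.

For an upper bound when $d=2$ and $m\neq0$, note that the degree one part of
$\tL Y(\phi)$ has multiplier $O(|k|^2)$. Its degree two part is supported on
collisions and has norm $\lesssim\|\nabla\phi\|$. Pairing with $\tT_s^*g$, and using
(\ref{energy}) and (\ref{enh2}), we get
$\|(\tT_t-1)Y(\phi)\|\lesssim\sqrt t\,\ell^{1/3+\eps/2}\|\nabla\phi\|$. Thus
$|1-\pi_t(k)|\leq1/2$ when $|k|$ is a small multiple of
$t^{-1/2}\ell^{-1/3-\eps/2}$. By (\ref{char}) and homogeneity,
$\omega(k)\lesssim\ell^{2/3+\eps}|k|^2$.

Finally, let $N_s'$ be the analogue of $N_s$ for the adjoint process. Then
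$$\chi\int(\pi_{2s}-\pi_s^2)|\wh\phi|^2dk\ =\ \<N'_s\phi,N_s\phi\>.$$
By (\ref{nu}) for both processes, $|\pi_{2s}(k)-\pi_s(k)^2|\lesssim s\E(k)$. Letting
$k\to0$ along a line,
\begin{equation}\label{slow}
|k\cdot(D(2s)-D(s))k|\ \lesssim\ \E(k)\qquad\hbox{for }t2^{-2J}\leq s\leq t.
\end{equation}
Hence $|k\cdot(D(t)-\bar D)k|\lesssim J\E(k)=o(Q(k))$, which shows
$D(t)^{-1/2}\bar DD(t)^{-1/2}\to I$. If $\iota\,m\cdot k=0$, then (\ref{slow}) gives
$|k\cdot(D(2t)-D(t))k|\lesssim(\log t)^{-2}|k|^2$ for all large $t$. This is
summable along dyadic sequences, so $k\cdot D(t)k\lesssim|k|^2$ for such $k$.
Together these bounds give (\ref{Dbounds}). \qed

\subsection{Proof of Theorem \ref{main}}

Let $\Sigma=(t\bar D)^{1/2}$ and $X(s)=\Sigma^{-1}(R(s)-vs)$ for $0\leq s\leq t$. The
matrices $(tD(t))^{-1/2}\Sigma$ are asymptotically orthogonal. So it is enough to
prove the limit for $s\mapsto X(st)$. Under $\bar P$, the law of $\xi(s)$ has density
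at most $1/(1-\rho)$ with respect to $P_\rho$. Also, $R$ makes bounded jumps at a
bounded rate, so $\sup_{s\leq t}|R(s)|\leq t^2$ outside an event of negligible
probability.

Let $h_0$ be of order $t\ell^{-3/8}$, with $t/h_0$ a power of $2$. The exponent is
chosen so that
$$\frac13+\frac1{50}\ <\ \frac38\ <\ \frac13+\frac1{13}.$$
\vskip .1cm

{\it Step 1: Short times.} We show
\begin{equation}\label{short}
\sup_{|s-s'|\leq h_0}|X(s)-X(s')|\ \to\ 0\quad\hbox{in probability}.
\end{equation}
By (\ref{Dbounds}), $|\Sigma^{-1}x|^2\lesssim t^{-1}\ell^{1/3+\eps}|x|_*^2$. So it
suffices to bound the increments of $R(s)-vs$ by $C\ell^{1/100}\sqrt{h_0}$ in the
norm $|\cdot|_*$.

Let $h_1=h_0/\lceil\ell^4\rceil$, and consider two integer times at distance at most
$2h_1$. Use the Markov property at the first time, sum over the possible positions
of $R$, and apply (\ref{tail}). The increment exceeds $\sqrt{h_0}$ with probability
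at most $t^Ce^{-c\ell^2}$. Outside a negligible event, $R$ also makes at most
$\ell^2$ jumps in each unit interval. Hence it remains to treat times $s<s'$ in
$h_1\Z$ with $s'-s\leq h_0$.

At each of these times we may assume, by (\ref{tail}), that
$|R(s)-vs|_*\leq\ell^2\sqrt t$. Cover these regions by balls of radius $\sqrt{h_0}$.
There are at most $\ell^C$ choices of $s,s'$ and of two such balls $U,U'$, with
centers $y,y'$. Suppose
$$|y'-y-v(s'-s)|_*\ \geq\ r:=\ell^{1/100}\sqrt{h_0},$$
and let $G=T_{s'-s-h_1}Y(1_{U'})$. By (\ref{grad}),
$$\bar P\big(R(s)\in U,\ R(s')\in U'\big)\ \lesssim\
E_\rho\Big[\max_{x\in U,\ \eta_x=0}|\nabla_xT_{h_1}G|\Big].$$
Let $G_1$ and $G_2$ be the conditional expectations of $G$ given the balls about
$y'-v(s'-s-h_1)$ of radii $r/2$ and $\ell^2\sqrt t$. By Proposition \ref{loc}(a),
$\|G-G_2\|$ is negligible, and
$$\|G_2-G_1\|\ \lesssim\ \ell\,h_0^{d/4}\exp(-\ell^{1/100}/2).$$
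By the same proposition with $\tau=h_1$, the function $T_{h_1}G_1$ does not depend on
the sites in $U$, up to a negligible error in $L^2$. Proposition \ref{smooth},
applied to $G_2-G_1$, now bounds the probability by $\ell^C\exp(-\ell^{1/100}/2)$. A
union bound gives (\ref{short}).
\vskip .2cm

{\it Step 2: Longer times.} Fix $\zeta\in\R^d$ and $\alpha>0$. Let
$f(x)=\exp(i\zeta\cdot x-\alpha|x|^2)$ and $f_u=e^{u\Delta/2}f$. We show
\begin{equation}\label{mart}
\max_{s\in h_0\Z\cap[0,t]}\big|\bar E[f(X(t))\,|\,\F_s]-f_{1-s/t}(X(s))\big|
\ \to\ 0\quad\hbox{in probability}.
\end{equation}
Put $\varphi_s(x)=f_{1-s/t}(\Sigma^{-1}(x-vs))$. For a dyadic subinterval
$I=[u,u+h]$ of $[0,t]$, with $h_0\leq h\leq u$, let
$$G_I\ =\ T_hY(\varphi_{u+h})-Y(\varphi_u).$$
The functions $\varphi_s$ and their Fourier transforms have Gaussian tails. Up to
negligible errors, therefore, $\varphi_u=P_h\varphi_{u+h}$, and Proposition
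\ref{linear} applies with $\beta=10$. By Proposition \ref{loc}(a), $G_I$ also
satisfies the hypotheses of Proposition \ref{smooth} after a negligible change in
$L^2$.

By scaling and (\ref{Dbounds}), $\int|k|^2|\wh\varphi_s|^2dk\lesssim\ell\,t^{d/2-1}$.
In $d=2$ with $m\neq0$, we have more precisely
$$\int(m\cdot k)^2|\wh\varphi_s|^2dk\ \lesssim\
(\det\bar D)^{1/2}\,e_1\cdot\bar D^{-1}e_1\ =\
\frac{e_2\cdot\bar De_2}{(\det\bar D)^{1/2}}\ \lesssim\ \ell^{-1/3+\eps}.$$
Thus $\|G_I\|^2\lesssim h\,\ell^{-1/13-1/3+\eps}$ in $d=2$. In $d\geq3$, taking
$\beta$ larger, $\|G_I\|^2\lesssim h\,t^{d/2-1}\ell^{-d}$.

For $s\leq u-h$, consider the bounded martingale
$$\Delta_I(s)\ =\ \bar E\big[\varphi_{u+h}(R(u+h))-\varphi_u(R(u))\,\big|\,\F_s\big].$$
By (\ref{grad}), its terminal value is $\nabla_{R(u-h)}T_hG_I(\xi(u-h))$. Let
$Z_I=\sup_{s\leq u-h}|\Delta_I(s)|$. Doob's inequality and Proposition \ref{smooth}
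give
$$\bar E[Z_I^2]\ \lesssim\ (\log\ell)\,h^{-d/2}\|G_I\|^2+t^{-1}.$$
There are $O(\ell^{3/8})$ intervals $I$. Since $1/3+1/13-3/8>1/30$, we obtain, in all
dimensions and for small $\eps$,
\begin{equation}\label{Z}
\bar E\big[\max_IZ_I^2\big]\ \lesssim\ \ell^{-1/30}.
\end{equation}

Given $s\in h_0\Z$ with $0\leq s<t$, consider the maximal dyadic intervals $[u,u+h]$
with $h\geq h_0$ and $u-s\geq h$. They tile $[s+h_0,t]$. By maximality $u<s+3h$, so
there are at most two of each length. Telescoping,
$$\big|\bar E[\varphi_t(R(t))-\varphi_{s+h_0}(R(s+h_0))\,|\,\F_s]\big|\ \lesssim\
(\log\ell)\max_IZ_I.$$
The right side does not depend on $s$, and tends to zero in $L^2$ by (\ref{Z}). The
bounded random variable $\max_s|\varphi_{s+h_0}(R(s+h_0))-\varphi_s(R(s))|$ tends to
zero in probability by (\ref{short}). By Doob's inequality, so do its conditional
expectations, uniformly in $s$. This proves (\ref{mart}).
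\vskip .2cm

{\it Step 3: Conclusion.} By (\ref{short}), we may restrict $X$ to the grid $h_0\Z$.
First take $\zeta=0$. Then $1-\bar E[f(X(t))|\F_s]$ is a nonnegative martingale,
whose mean is $O(\alpha)+o(1)$ by (\ref{mart}). So it stays below $1/2$ with
probability at least $1-O(\alpha)-o(1)$. As $\sup_{u\leq1}f_u(x)\to0$ when
$|x|\to\infty$, (\ref{mart}) shows that $\max_s|X(s)|$ is tight.

We may therefore let $\alpha\downarrow0$ in (\ref{mart}), using Doob's inequality once
more. Thus
$$\exp\big\{i\zeta\cdot X(s)-|\zeta|^2(1-s/t)/2\big\}$$
differs from a martingale bounded by $1$ by an amount which tends to zero in
probability, uniformly in $s$. Let $\sigma\leq\sigma'\leq t$ be stopping times on the
grid, with $\sigma'$ measurable with respect to $\F_\sigma$. Optional stopping gives
$$\bar E\big[e^{i\zeta\cdot(X(\sigma')-X(\sigma))}\,\big|\,\F_\sigma\big]
-e^{-|\zeta|^2(\sigma'-\sigma)/(2t)}\ \to\ 0$$
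in $L^1$, uniformly in $\sigma$ and $\sigma'$.

When $\sigma'-\sigma=o(t)$, this says $X(\sigma')-X(\sigma)\to0$ in probability. So
the processes are tight by Aldous' criterion \cite{A}. For deterministic times, it
says that the increments are asymptotically independent and Gaussian, with the
Brownian variances. This proves the weak convergence.

The same display shows that the joint characteristic functions, conditional on
$\F_0$, converge in $L^1$ to the Brownian ones. By tightness and Markov's inequality,
the conditional laws give most of their mass to a fixed compact set, with high
probability. Hence they converge to Wiener measure in probability. Finally,
(\ref{Dbounds}) was proved in Proposition \ref{linear}. \qed

\end{document}
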